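\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\begin{center}
{\Large\bf Smooth Approximation of Continuous Flows and\\[1ex]
Their Realization as Nonsmooth Differential Systems}
\vskip8pt
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{12cm}
{\bf Abstract.} Let $M$ be a smooth manifold of dimension $n\ne4,5$. We first show that a continuous flow on $M$ is topologically equivalent to one generated by a continuous vector field, or by a differential inclusion, if and only if its local sections are manifolds. For $n\le3$ this covers all flows. We then show that every continuous flow on $M$, whatever its sections, is a uniform limit of $C^\infty$ flows. Both statements fail in dimensions four and five. Finally we give applications to smooth Morse-Lyapunov functions, to generic continuous flows and to semiflows.

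\vskip10pt
\centerline{\bf Contents}
\begin{enumerate}
\item Introduction
\item Preliminaries
\item Realization of Tame Flows
\item Smooth Approximation of Flows
\item Dimensions Four and Five
\item Morse-Lyapunov Functions and Other Applications
\end{enumerate}
\end{minipage}
\end{center}

\section{Introduction}

Smooth methods apply to many systems that are not smooth. Consider the differential inclusion
\begin{equation}\label{e:inc}
x'(t)\in F(x(t))
\end{equation}
under the usual assumptions:
\begin{itemize}
\item[(H1)] the values of $F$ are nonempty, compact and convex;
\item[(H2)] $F$ is upper semicontinuous.
\end{itemize}
Clarke, Ledyaev and Stern \cite{CLS} found $C^\infty$ Lyapunov functions for its strongly asymptotically stable equilibria. Li \cite{Li} found $C^\infty$ Morse-Lyapunov functions for all its strong attractors and based a Morse theory on them. See also Fathi and Pageault \cite{FP} for continuous vector fields. The proofs in \cite{CLS,Li} depend on the fact that (\ref{e:inc}) can be approximated by regular systems, because its right-hand side can be.

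A dynamical system need not come with a right-hand side. The orbits of a continuous flow on a manifold may be nowhere differentiable, and then there is nothing to mollify. Thus the reach of the smooth theory depends on two questions.
\begin{itemize}
\item[(Q1)] Which continuous flows take the form (\ref{e:inc}) after a continuous change of coordinates and of time?
\item[(Q2)] Is every continuous flow a limit of smooth flows?
\end{itemize}

For continuous vector fields, (Q1) goes back to H\'ajek \cite{Haj}, who asked whether all flows arise in this way. Chewning \cite{Ch} observed that the local sections of such a flow must be manifolds, and gave a flow on $\R^4$ for which they are not. In dimension at most three this obstruction is absent \cite{CO}. On compact surfaces Gutierrez \cite{Gu} proved that every continuous flow is equivalent to a $C^1$ flow. Hart \cite{Har} treated the generators of flows that are already $C^r$, and Calegari \cite{Ca} proved a related smoothing theorem for two-dimensional leaves in $3$-manifolds. The analogue of (Q2) for a single homeomorphism is understood outside dimension four; see Munkres \cite{Mun} and M\"uller \cite{Mu}. Those results do not answer (Q2), since smoothing the time-$t$ maps destroys the group law. We know of no earlier answer to (Q2), and no converse to Chewning's observation, in dimension three or more.

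We now describe our results. Call a flow {\em tame} if its local sections are topological manifolds. Let $M$ be a smooth manifold of dimension $n$, compact or not.
\begin{itemize}
\item[(A)] {\em If $n\ne4,5$, a continuous flow on $M$ is equivalent to one generated by $(\ref{e:inc})$ if and only if it is tame. In that case $F$ can be taken to be a continuous vector field with unique solutions} (Theorem \ref{t:real}).
\item[(B)] {\em If $n\ne4,5$, every continuous flow on $M$ is a uniform limit of $C^\infty$ flows} (Theorem \ref{t:app}).
\item[(C)] {\em For $n=4$ and $n=5$ there are tame flows on closed manifolds for which both conclusions fail} (Theorem \ref{t:45}).
\end{itemize}
By (A), the theory of \cite{Li} applies, in suitable coordinates, to every tame flow on $\R^n$ with $n\ne4,5$, and in particular to every continuous flow on $\R^3$. From (B) we deduce that on closed manifolds of these dimensions the structurally stable flows are dense among all continuous flows, and that the general density theorem holds for continuous flows.

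Here is the plan of the proofs. We remove disjoint flow boxes, called holes, so that the rest of the manifold carries a time function. On the rest one can proceed level by level, and recurrence causes no conflict. For (A) we smooth the flow there by the theorems of Kirby and Siebenmann. We then fill each hole with a continuous vector field having exactly the original passage map. For (B) we replace wild sections by Quinn's resolutions, and fill each hole at the cost of one arbitrarily small jump. The product structure theorem was used earlier by Pinto de Moura, Robinson and S\'anchez-Gabites \cite{PRS} to smooth a Lyapunov function outside an attractor, where there is no recurrence.

\section{Preliminaries}

Manifolds are second countable and have no boundary unless we say otherwise. Smooth means $C^\infty$, and $I=[0,1]$. We fix a complete Riemannian metric on $M$, with distance $d$. A {\em majorant} is a positive continuous function. A map is {\em arbitrarily close} to another if their pointwise distance can be made smaller than any given majorant. A property holds {\em near} a set if it holds on a neighborhood of that set.

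\subsection{Flows and sections}

A {\em flow} $\Phi$ is a continuous action of $\R$, and $\Fix\Phi$ is its set of fixed points. It is {\em generated} by (\ref{e:inc}), where $F(x)\subset T_xM$, if the solutions of (\ref{e:inc}) are precisely the pieces of its trajectories. So a generating vector field has unique solutions in both directions of time. Two flows are {\em equivalent} if a homeomorphism $h$ carries the oriented orbits of one onto those of the other. They are {\em conjugate} if $h$ also preserves time.

A set $X\subset M$ is a {\em section} if, for some open interval $J\ni0$, the map $(x,t)\mapsto\Phi_tx$ is a homeomorphism of $X\times J$ onto an open set. We call this set a {\em flow box} and write it as $X\times J$. Every point outside $\Fix\Phi$ lies on a section \cite{Wh}.

\begin{definition}
A flow is {\em tame} if its sections are topological manifolds.
\end{definition}

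An orbit meets a flow box in countably many segments $\{x\}\times J$, and these are the components of the intersection. Hence two sections through one point are locally homeomorphic, and tameness is invariant under equivalence. Every section is a Euclidean neighborhood retract (ENR) and a homology $(n-1)$-manifold. For $n\le3$ every flow is tame \cite{CO}.

A flow $\Psi$ is {\em $\ve$-close} to $\Phi$, for a majorant $\ve$, if
\begin{equation}\label{e:close}
d(\Psi_tx,\Phi_tx)<\ve(x),\qquad x\in M,\ |t|\le1.
\end{equation}
If $\ve$ is small, a local flow satisfying (\ref{e:close}) wherever it is defined is complete.

\begin{remark}\label{r:close}
If $(A_\nu)$ is a locally finite cover by compact sets, so is $(\Phi_{[-1,1]}A_\nu)$. Thus (\ref{e:close}) amounts to a locally finite family of conditions on compact sets, each of which can be checked by uniform continuity. In particular, the following operations give flows arbitrarily close to $\Phi$.
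\begin{enumerate}
\item[(1)] Conjugate $\Phi$ by a homeomorphism close to the identity.
\item[(2)] Divide the speed of $\Phi$ by a continuous function $w\ge1$, approximate the result, and multiply the speed of the approximation by $w$.
\item[(3)] If a continuous vector field generates $\Phi$, replace it by a nearby smooth field. Here one uses the Arzel\`a--Ascoli theorem and uniqueness of solutions.
\end{enumerate}
\end{remark}

\subsection{Facts from the topology of manifolds}

Let $Q$ be a topological manifold, let $C,D\subset Q$ be closed, and let $V$ be an open neighborhood of $D$. A smooth structure $\Gamma$ on $Q\times I$ which restricts to $\Sigma$ on $Q\times\{0\}$ and equals $\Sigma\times I$ near $C\times I$ is a {\em concordance rel $C$} between its two ends.

\begin{itemize}
\item[(T1)] {\em Concordance implies isotopy} \cite[Essay I, Theorem 4.1]{KS}. Let $\dim Q\ge5$ and let $\Gamma$ be as above. There is a homeomorphism of $Q\times I$, arbitrarily close to the identity and preserving both ends, which is the identity near $C\times I$ and outside $V\times I$, and is a diffeomorphism from $\Sigma\times I$ to $\Gamma$ near $(C\cup D)\times I$.

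\item[(T2)] {\em Product structure theorem} \cite[Essay I, Theorem 5.1]{KS}. Let $\dim Q\ge5$. A smooth structure on $Q\times\R$ that is a product on $U\times\R$, for an open $U\supset C$, is concordant rel $C\times\R$ to a product structure $\Sigma\times\R$.

\item[(T3)] {\em Low dimensions} \cite{Mo,Mun,Ham}. Let $\dim Q\le3$, with boundary allowed. A smooth structure given near $C$ agrees near $C$ with a smooth structure on $Q$. If two smooth structures on $Q$ agree near $C$, there is a homeomorphism, arbitrarily close to the identity, which is the identity near $C$ and outside $V$, and is a diffeomorphism from the first structure to the second near $C\cup D$.

\item[(T4)] {\em Deformation of embeddings} \cite[Theorem 5.1 and the proof of Corollary 1.3]{EK}. Let $K\subset Q$ be compact.

(a) Let $O\supset K$ be open and $\eta>0$. Every embedding $O\to Q$ sufficiently close to the inclusion agrees near $K$ with a homeomorphism that has compact support in $O$ and moves points less than $\eta$.

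(b) Let the open sets $O_1,\dots,O_N$ cover $K$. Every homeomorphism supported in $K$ and sufficiently close to the identity is a product $k_1\cdots k_N$, where $k_i$ has compact support in $O_i$.
\end{itemize}

A compactly supported homeomorphism of an open $m$-ball is isotopic to the identity with compact support, by Alexander's trick. So (T1) and (T3) imply that for $m\ne4$ it is a uniform limit of compactly supported diffeomorphisms; compare \cite{Mu}.

A compact subset of an ENR is {\em cell-like} if it contracts in each of its neighborhoods. A proper surjection with cell-like fibers is a {\em cell-like map}. Compositions of such maps between ENRs are cell-like, and a finite-dimensional cell-like image of a manifold is an ENR homology manifold \cite{Da}. A {\em resolution} of an ENR homology manifold $X$ is a cell-like map onto $X$ from a manifold of the same dimension.

\begin{itemize}
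\item[(T5)] {\em Cell-like approximation} \cite{Si}. A cell-like map between manifolds of the same dimension $\ge5$ is arbitrarily close to a homeomorphism.

\item[(T6)] {\em Resolutions} \cite{Q1,Q2}. Let $X$ be an ENR homology manifold of dimension $\ge5$.

(a) $X$ has a resolution if and only if Quinn's index of each component is $1$. The index can be computed on any nonempty connected open subset, and is $1$ for a space whose product with $\R$ is a manifold.

(b) If $f^\pm:N^\pm\to X$ are resolutions, there is a homeomorphism $h:N^-\to N^+$ with $f^+h$ arbitrarily close to $f^-$.
\end{itemize}

\subsection{A time function outside disjoint holes}

The choice of disjoint sections in the next proof follows Bowen and Walters \cite{BW}.

\begin{lemma}\label{l:form}
Let $\Phi$ have no fixed points. After dividing its speed by a continuous function $w\ge1$, one can find
\begin{enumerate}
\item[$(1)$] a locally finite family of flow boxes $B_i=X_i\times(-7,7)$ with disjoint compact closures, and compact sets $K_i\subset X_i$;
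\item[$(2)$] a continuous $\tau:M\to[0,\infty)$ such that $\tau(\Phi_tx)=\tau(x)+t$ along every orbit segment that misses the \emph{cores} $K_i\times[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a locally finite sequence of relatively compact flow boxes $Y_k\times(-2b_k,2b_k)$, with $b_k<1/8$, and compact sets $D_k\subset Y_k$ such that the sets $D_k\times[-b_k,b_k]$ cover $M$. For each $k$ in turn, choose finitely many compact patches, each lying in a level $Y_k\times\{t\}$ with $|t|<b_k$. We require that they be disjoint from one another and from the earlier patches, and that their relative interiors project onto a cover of $D_k$. This is possible because each segment $\{y\}\times[-b_k,b_k]$ meets the earlier patches in a finite set.

Enumerate the relative interiors of all patches as $X_i$, and choose compact sets $S_i\subset X_i$ which still have the covering property. Every orbit segment of duration $1$ then meets $S=\bigcup S_i$. For small $a_i\in(0,1]$ the boxes $X_i\times(-7a_i,7a_i)$ are locally finite and have disjoint compact closures.

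Let $K_i$ be a compact neighborhood of $S_i$ in $X_i$. Choose a continuous $\beta:M\to I$ that vanishes on $S$ and equals $1$ outside $\bigcup K_i\times[-a_i,a_i]$. Choose a continuous $w\ge1$ that equals $1/a_i$ on the $i$-th box. Set
$$
\tau(x)=\int_0^\infty w(\Phi_{-s}x)\,\min_{0\le u\le s}\beta(\Phi_{-u}x)\,ds .
$$
The integrand vanishes for $s\ge1$, so $\tau$ is continuous. If $\beta=1$ on $\Phi_{[0,t]}x$, then
$$
\tau(\Phi_tx)=\tau(x)+\int_0^tw(\Phi_sx)\,ds .
$$
Taking $\int w\,dt$ as the new time gives the lemma.
\end{proof}

The following notation accompanies the lemma. Choose open sets $X_i'\supset K_i$ with compact closure in $X_i$. The {\em holes} are the sets $X_i'\times(-5,5)$, and $Z$ is the complement of their union. If $x\in Z$, then $\Phi_{[-3,3]}x$ misses the cores; in particular $\tau(x)\ge3$. For $j=0,1,\dots$ put
\begin{align*}
L_j&=\{x:\ \tau(x)=j,\ \ \Phi_{[-1,2]}x\ \text{misses the cores}\},\\
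C_j&=\{\Phi_{j-\tau(x)}x:\ x\in Z,\ j\le\tau(x)\le j+1\}.
\end{align*}
Then $E_j=L_j\times(-1,2)$ is a flow box, with coordinates $x\mapsto(\Phi_{j-\tau(x)}x,\ \tau(x)-j)$. The set $C_j$ lies in $L_j$ and is closed in $M$, and
\begin{equation}\label{e:Z}
Z\subset\bigcup_j C_j\times[0,1].
\end{equation}
We also put $C_j'=L_j\cap\Phi_1C_{j-1}$, with $C_0'=\emptyset$.

\section{Realization of Tame Flows}

This section answers (Q1).

\begin{theorem}\label{t:real}
Let $\Phi$ be a flow on a smooth manifold $M$ of dimension $n\ne4,5$. The following are equivalent.
\begin{enumerate}
\item[$(1)$] $\Phi$ is tame.
\item[$(2)$] $\Phi$ is equivalent to a flow on $M$ generated by a continuous vector field.
\item[$(3)$] $\Phi$ is equivalent to a flow on $M$ generated by an inclusion $(\ref{e:inc})$ satisfying {\rm(H1)} and {\rm(H2)}.
\end{enumerate}
The equivalence in $(2)$ can be chosen arbitrarily close to the identity. If $\Phi$ has no fixed points, it can moreover be chosen to be a conjugacy.
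\end{theorem}

We first make the flow smooth outside the holes. We then show that small homeomorphisms are time-one maps of continuous equations, and use this to fill the holes.

\subsection{Smoothing outside the holes}

\begin{lemma}\label{l:outside}
Let $n\ne4,5$, and let $\Phi$ be a tame flow as in the conclusion of Lemma \ref{l:form}. There is a homeomorphism $H$ of $M$, arbitrarily close to the identity, such that $H\Phi H^{-1}$ is generated by a smooth vector field near $H(Z)$.
\end{lemma}

\begin{proof}
Let $\Theta_{-1}$ be the given smooth structure. We construct structures $\Theta_j=h_j^*\Theta_{j-1}$, where $h_j$ is arbitrarily close to the identity and is supported in $E_j$, so that $\Phi$ and $\tau$ are $\Theta_j$-smooth near
$$
\big(C_j\times[0,3/2]\big)\ \cup\ \bigcup_{i<j}C_i\times[0,1].
$$

Suppose that $\Theta_{j-1}$ has been found. The union over $i<j$ meets $E_j$ in $C=C_j'\times(-1,0]$. By the induction hypothesis, $C_j'$ has an open neighborhood $U$ in $L_j$ such that $\Phi$ and $\tau$ are smooth on $U\times(-1,1/2)$. So $\Theta_{j-1}$ is a product structure on that set.

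Let $n\ge6$. Take a smooth isotopy of embeddings $e_s:(-1,2)\to(-1,2)$, fixed on $(-1,1/4]$, such that $e_0=\id$ and $e_1$ has image $(-1,1/2)$. Pulling back by $\id\times e_s$ gives a concordance rel $C$ from $\Theta_{j-1}|_{E_j}$ to a structure that is a product on all of $U\times(-1,2)$. By tameness $L_j$ is a manifold, of dimension at least $5$. Hence (T2) shows that $\Theta_{j-1}|_{E_j}$ is concordant rel $C$ to a product structure $\Pi$ on $E_j$.

Put $D=C_j\times[0,3/2]$. This set is closed in $M$, so it has an open neighborhood $V$ whose closure in $M$ lies in $E_j$. Apply (T1) to $Q=E_j$ and the concordance from $\Pi$ to $\Theta_{j-1}$, and restrict to the end $Q\times\{1\}$. We obtain $h_j$, equal to the identity near $C$ and outside $V$, with $h_j^*\Theta_{j-1}=\Pi$ near $D$. For $n\le3$ the two assertions of (T3) give $\Pi$ and $h_j$ directly. Extend $h_j$ by the identity. Both $\Phi$ and $\tau$ are smooth for $\Pi$, and nothing has changed near the earlier sets $C_i\times[0,1]$. This completes the induction.

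Since $E_j\subset\tau^{-1}(j-1,j+2)$, the supports form a locally finite family. If the $h_j$ are small enough, $H=\lim h_0h_1\cdots h_j$ is a homeomorphism as close to the identity as we wish. By (\ref{e:Z}) it has the required property.
\end{proof}

\subsection{Homeomorphisms as time-one maps}

The device of running infinitely many smooth motions in finite time is familiar from the theory of solution funnels; compare Pugh \cite{Pu}. Here it must be done without losing uniqueness.

\begin{lemma}\label{l:timeone}
Let $Q$ be a Riemannian manifold of dimension $m\ne4$, let $K\subset Q$ be compact, and let $\eta>0$. There is $\delta>0$ with the following property. Every homeomorphism $k$ supported in $K$ and within $\delta$ of the identity is the time-one map of an equation $x'=v(x,t)$, $t\in I$, with unique solutions in both directions of time. The field $v$ is continuous, has compact support, vanishes at $t=0$ and $t=1$, and satisfies $|v|\le\eta$.
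\end{lemma}

\begin{proof}
The case $m=0$ is trivial. Choose compact sets $K=K_1,K_2,\dots$, each in the interior of the next and all inside one compact set $K_\infty$. The {\em speed} of a smooth isotopy $g^s$, $s\in I$, is $\sup|\partial_sg^s|$.

\medskip
\noindent{\em Claim.} For each $j$ there is $\delta_j>0$ such that every homeomorphism supported in $K_j$ and within $\delta_j$ of the identity is a uniform limit of diffeomorphisms that are reached from the identity by smooth isotopies supported in $K_{j+1}$, stationary near $s=0,1$, and of speed at most $4^{-j}\eta$.
\medskip

There is a number $N$ such that, for all small $r>0$, the set $K_\infty$ is covered by $N$ open sets, each a finite union of geodesic balls of radius $r$ with disjoint closures. To see this, center the balls at a maximal $r$-separated subset of $K_\infty$. By comparison of volumes each closed ball meets a bounded number of others, so a bounded number of colors suffices. Fix $r$ so small that $6Nr\le4^{-j}\eta$ and that the balls meeting $K_j$ lie in $K_{j+1}$. Discard the other balls.

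By (T4)(b), a sufficiently small homeomorphism supported in $K_j$ is a product of $N$ factors, one supported in each of the $N$ sets. On each ball, approximate the corresponding factor by a compactly supported diffeomorphism $g$. In normal coordinates put $g_\lambda(x)=\lambda g(x/\lambda)$ for $0<\lambda\le1$, extended by the identity. For small $\lambda$ the map $gg_\lambda^{-1}$ is uniformly close to $g$, and the path $g_\mu g_\lambda^{-1}$, $\lambda\le\mu\le1$, joins it to the identity. So we may assume that $g$ is the end of a smooth isotopy $g^s$ with compact support in the ball.

This isotopy may be very fast. Let $c$ be a compactly supported radial diffeomorphism of the ball that equals $x\mapsto\mu x$ on a concentric ball containing the support of the isotopy. Write
$$
g=c^{-1}\circ(cgc^{-1})\circ c .
$$
The maps $c$ and $c^{-1}$ are reached by radial isotopies of speed at most $r$. The isotopy $cg^sc^{-1}(x)=\mu g^s(x/\mu)$ has speed $O(\mu)$, which is at most $r$ for small $\mu$. Disjoint balls can be treated simultaneously. So we have $3N$ successive isotopies of speed at most $r$. Running them in unit time, with pauses, gives speed at most $6Nr$. This proves the claim.

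We may assume that $\delta_j\to0$. Take $\delta=\delta_1$ and $k^{(1)}=k$. Given $k^{(j)}$, choose $g_j$ as in the claim so that $k^{(j+1)}=k^{(j)}g_j^{-1}$ is within $\delta_{j+1}$ of the identity. It is supported in $K_{j+1}$, so the process continues. Since $k=k^{(j+1)}g_j\cdots g_1$, the products $g_j\cdots g_1$ converge uniformly to $k$.

Run the isotopy leading to $g_j$ during $[1-2^{1-j},\,1-2^{-j}]$. The resulting field $v$ is smooth for $t<1$, and $|v|\le2^{-j}\eta$ on the $j$-th interval. So it extends continuously by $v(\cdot,1)=0$. The solution starting at $x$ ends at $k(x)$. Distinct solutions do not meet for $t<1$ because $v$ is smooth there, and they do not meet at $t=1$ because $k$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{t:real}}

It is clear that (2) implies (3). Suppose that a flow is generated by (\ref{e:inc}) and that $x$ is not fixed. Then $0\notin F(x)$, since otherwise the constant path would be a solution. By (H1) and (H2), in a chart at $x$ there is a linear function that is bounded below by a positive constant on $F(y)$ for all $y$ near $x$. It increases strictly along orbits near $x$, so a piece of its level hyperplane is a section. Thus (3) implies (1). This is Chewning's argument.

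Now let $\Phi$ be tame. Assume first that it has no fixed points. A positive continuous multiple of a nonvanishing field with unique solutions again has unique solutions. So it suffices to find a conjugacy for the time-changed flow of Lemma \ref{l:form}. By Lemma \ref{l:outside} we may also assume that $\Phi$ is generated near $Z$ by a smooth field $Y_0$. We treat each box $B=X\times(-7,7)$ separately and drop the index $i$.

\medskip
\noindent{\em Step 1: a smooth filling.} The smooth flow on $X\times(-7,-5)$ induces a smooth structure $\Sigma$ on its orbit space $X$. Using partitions of unity on the orbit spaces of the two ends of $B$, choose continuous functions
$$
u^-:X\to(-11/2,-5),\qquad u^+:X\to(5,6)
$$
whose graphs are smooth hypersurfaces transverse to $Y_0$. Put $\ell=u^+-u^-$ and $W=\{(x,t):u^-(x)\le t\le u^+(x)\}$. The homeomorphism
\begin{equation}\label{e:par}
X\times I\to W,\qquad (x,\theta)\mapsto\big(x,\ u^-(x)+\theta\ell(x)\big),
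\end{equation}
pulls back the smooth structure of $W$ to a concordance rel $X\setminus X'$ starting at $\Sigma$. Indeed, over a neighborhood of $X\setminus X'$ the flow is smooth along whole segments of $W$. By (T1) or (T3), there is a diffeomorphism $g:X_\Sigma\times I\to W$ which is arbitrarily close to (\ref{e:par}) and equals it near $(X\setminus X')\times I$.

Let $\tilde\ell$ be a $\Sigma$-smooth approximation of $\ell$, equal to $\ell$ near $X\setminus X'$. The smooth field $g_*(\tilde\ell^{-1}\partial_\theta)$ equals $Y_0$ outside a compact subset of $W$. Along $\partial W$ both fields increase the coordinate $\theta\circ g^{-1}$. Interpolate between them in a thin collar of $\partial W$. This gives a smooth field $Y$ on $B$, equal to $Y_0$ outside a compact subset of $W$. Its orbits cross $W$ from bottom to top. As parametrized curves they are uniformly as close as we wish to those of $\Phi$.

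\medskip
\noindent{\em Step 2: correcting the passage.} The $Y$-orbit entering $W$ over $x$ leaves it over a point $k(x)$, after a time $T(x)$. The homeomorphism $k$ and the continuous function
$$
c(x)=\ell(x)-T(k^{-1}x)
$$
are supported in $\ol{X'}$. The structure $\Sigma$ was fixed before $g$ was chosen. So we may assume that $c$ is small, and that Lemma \ref{l:timeone} applies to $k^{-1}$ on $X_\Sigma$ with a prescribed small $\eta$. Let $v$ be the resulting field.

The slab just below $W$ has smooth coordinates $(x,s)\in X_\Sigma\times I$, where $s=t-u^-(x)+1$, and there $Y=\partial_s$. Let $\gamma$ be a bump function supported in $(0,1/2)$, with integral $1$. On the slab replace $Y$ by
$$
Y'=\begin{cases}
\big(1+c(x)\gamma(s)\big)^{-1}\partial_s,& 0\le s\le1/2,\\[1ex]
\partial_s+2v(x,2s-1),&1/2\le s\le1,
\end{cases}
$$
and put $Y'=Y$ elsewhere. Then $Y'$ is continuous, has unique solutions, and equals $Y_0$ outside a compact subset of $B$.

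An orbit entering the slab over $x$ is delayed by $c(x)$ and moved to $k^{-1}x$. Hence it leaves $W$ over $x$, after the total time
$$
1+c(x)+T(k^{-1}x)=1+\ell(x).
$$
This is exactly what the $\Phi$-orbit does. Send the point reached by $\Phi$ at a given time after entering the slab to the point reached by $Y'$ at the same time. This defines a homeomorphism of the union of the slab and $W$. It is the identity at both ends and outside a compact set, and it is as close to the identity as we wish. Doing this in every box and extending by the identity, we obtain the required conjugacy.

\medskip
\noindent{\em Step 3: fixed points.} If $\Fix\Phi\ne\emptyset$, apply Steps 1 and 2 on $M_0=M\setminus\Fix\Phi$. A conjugacy close enough to the identity extends by the identity to a homeomorphism of $M$. Let $Y'$ be the resulting complete field on $M_0$. Choose a continuous $\lambda:M_0\to(0,1]$ with $\lambda(x)|Y'(x)|\le d(x,\Fix\Phi)$. Then $\lambda Y'$ extends continuously by zero. On $M_0$ it has the same oriented orbits as $Y'$, and its solutions stay in $M_0$ for all positive and negative times. So solutions are unique at the fixed points too. \hfill$\Box$

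\begin{remark}
For any flow $\Phi$ and any $k\ge1$, the flow $\Phi\times\id$ on $M\times\R^k$ is tame, because $X\times\R$ is a manifold for every section $X$. Hence, if $n+k\ge6$, it is equivalent to the flow of a continuous vector field.
\end{remark}

\section{Smooth Approximation of Flows}

We turn to (Q2). No assumption on the sections is made here.

\begin{theorem}\label{t:app}
Let $\Phi$ be a flow on a smooth manifold $M$ of dimension $n\ne4,5$, and let $\ve$ be a majorant.
\begin{enumerate}
\item[$(1)$] There is a smooth vector field on $M$ whose flow is $\ve$-close to $\Phi$.
\item[$(2)$] If $\Lambda\supset\Fix\Phi$ is closed and invariant, there is a flow $\ve$-close to $\Phi$ that equals $\Phi$ on $\Lambda$ and is smooth on $M\setminus\Lambda$.
\end{enumerate}
\end{theorem}

The main task is to approximate a flow by tame ones. This cannot be done in one flow box at a time, since the local type of a section is constant along each orbit.

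\subsection{Two lemmas on resolutions}

In both lemmas $X$ is a section of a flow on a manifold of dimension $n\ge6$.

\begin{lemma}\label{l:ext}
Let $f:N\to O$ be a resolution of an open subset of $X$, and let $C\subset O$ be closed in $X$. Then $X$ has a resolution that agrees with $f$ over a neighborhood of $C$.
\end{lemma}

\begin{proof}
Choose an open $O'$ with $C\subset O'\subset\ol{O'}\subset O$. In $N$, collapse to a point each fiber over $O\setminus O'$. The quotient is a cell-like image of $N$. It is finite-dimensional, being the union of $f^{-1}(O')$ and $O\setminus O'$. Glue it to $X\setminus\ol{O'}$ along $O\setminus\ol{O'}$. The result is an ENR homology manifold $X^*$, with a cell-like map to $X$ that equals $f$ over $O'$.

Each point of $X^*$ has a neighborhood that is resolvable or is open in $X$. By (T6)(a) there is a resolution $N^*\to X^*$. Over the open manifold $f^{-1}(O')$ replace it by a homeomorphism, using (T5) with an error tending to zero at the frontier. The new map is still cell-like. Its composition with $X^*\to X$ is the desired resolution.
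\end{proof}

\begin{lemma}\label{l:uni}
Let $f^\pm:N^\pm\to X$ be resolutions that are identified with each other over the complement of a compact set $K$. Let $X'\supset K$ be open and relatively compact, and let $\delta>0$. There is a homeomorphism $h:N^-\to N^+$ that equals the given identification over $X\setminus X'$ and satisfies $d(f^+h,f^-)<\delta$.
\end{lemma}

\begin{proof}
Let $K'\subset X'$ be a compact neighborhood of $K$. Collapsing the fibers over $K'$ produces the same space $X^*$ from $N^-$ and from $N^+$. The maps $N^\pm\to X^*$ are resolutions and are homeomorphisms off $K'$. Apply (T6)(b) to their restrictions over $X'$, with a small error tending to zero at the frontier. Near the frontier both resolutions are homeomorphisms. So the resulting $h$ extends by the given identification.
\end{proof}

\subsection{Approximation by tame flows}

\begin{proposition}\label{p:tame}
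If $n\ge6$, every flow without fixed points is arbitrarily close to a tame flow without fixed points.
\end{proposition}

\begin{proof}
By Remark \ref{r:close}(2) we may assume that $\Phi$ is as in the conclusion of Lemma \ref{l:form}.

\medskip
\noindent{\em Step 1: resolving the flow near $Z$.} We choose resolutions $f_j:N_j\to L_j$ successively. The map $\Phi_1$ transports $f_{j-1}$ to a resolution of $L_j\cap\Phi_1L_{j-1}$. This is an open subset of $L_j$ containing the closed set $C_j'$. By Lemma \ref{l:ext}, choose $f_j$ to agree with the transported resolution over an open set $O_j$ with $C_j'\subset O_j\subset L_j\cap\Phi_1L_{j-1}$. We take $O_0=\emptyset$. The set
$$
U=\bigcup_j\Big(L_j\times(0,1)\ \cup\ O_j\times\{0\}\Big)
$$
is open and contains $Z$. Join $N_{j-1}\times(0,1)$ to $N_j\times(0,1)$ along $f_j^{-1}(O_j)$, for each $j$. This gives a space $\widetilde U$ and a map $\pi:\widetilde U\to U$. Over small flow boxes, $\pi$ is the product of a resolution with the identity of an interval. Hence $\widetilde U$ is an $n$-manifold, $\pi$ is cell-like, and $\Phi$ lifts to a tame local flow on $\widetilde U$. Every orbit segment in $U$ lifts, uniquely once its initial point is lifted.

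\medskip
\noindent{\em Step 2: filling the holes.} Consider one box $B=X\times(-7,7)$. The sets $N^\pm=\pi^{-1}(X\times\{\pm6\})$ are sections of the lifted flow. So they are manifolds, and $\pi$ gives resolutions $f^\pm:N^\pm\to X$. The lifted flow identifies them over the open set of those $x$ for which $\{x\}\times[-6,6]\subset U$. The complement of that set is a compact subset of $X'$. Choose $h:N^-\to N^+$ by Lemma \ref{l:uni}, with a number $\delta$, depending on the box, to be fixed below.

Let $Z^\circ=M\setminus\bigcup\ol{X_i'}\times[-5,5]$. Give $N^-\times(-7,7)$ the translation flow. There is a flow-preserving homeomorphism
$$
\iota:(f^-\times\id)^{-1}(Z^\circ\cap B)\longrightarrow\pi^{-1}(Z^\circ\cap B).
$$
It is given by the identity of $N^-$ for $t<-5$, by $h$ for $t>5$, and by the lifted flow over $X\setminus\ol{X'}$. These rules agree on their overlaps, and $\pi\iota$ is within $\delta$ of $f^-\times\id$ in the $X$-coordinate.

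Attach $N^-\times(-7,7)$ to $\pi^{-1}(Z^\circ)$ by $\iota$, for every box. The resulting space $M'$ carries a tame local flow without fixed points. Extend $\pi$ to a map $p:M'\to M$ by setting, on each attached piece,
$$
p(y,t)=(f^-y,\,t)\quad(t\le0),\qquad p(y,t)=(f^+hy,\,t)\quad(t>0).
$$
The map $p$ need not be continuous at $t=0$. It takes trajectories to trajectories of $\Phi$, except for a jump smaller than $\delta$ at each crossing of $N^-\times\{0\}$. A time interval of length $2$ contains at most one such crossing.

\medskip
\noindent{\em Step 3: returning to $M$.} By (T5) there are homeomorphisms
$$
g:\pi^{-1}(Z^\circ)\to Z^\circ,\qquad g_B:N^-\times(-7,7)\to B,
$$
arbitrarily close to $\pi$ and to $f^-\times\id$. Let $B'=X''\times[-6,6]$, where $X''$ is a compact neighborhood of $\ol{X'}$ in $X$. Fix an open neighborhood $O$ of the frontier of $B'$, with compact closure in $Z^\circ\cap B$. Neither $B'$ nor $O$ depends on $\delta$.

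If $\delta$ and the errors of $g$ and $g_B$ are small, then $g\iota g_B^{-1}$ is defined on $O$ and is as close to the inclusion as we wish. By (T4)(a) it agrees near the frontier of $B'$ with a small homeomorphism supported in $O$. Let $k$ be the homeomorphism of $M$ obtained by combining these over all boxes. Define $q:M\to M'$ by
$$
q=g_B^{-1}\ \text{ on each }B',\qquad q=g^{-1}k\ \text{ elsewhere}.
$$
The formulas agree near the frontiers, so $q$ is a local homeomorphism. Pull back the local flow of $M'$ by $q$. We obtain a tame local flow $\Psi$ on $M$ without fixed points.

The map $pq$ can be made arbitrarily close to the identity. It takes each segment $\Psi_{[-1,1]}x$, as far as that segment is defined, to a trajectory of $\Phi$ with at most one arbitrarily small jump. As in Remark \ref{r:close}, we can therefore arrange (\ref{e:close}) for any given majorant. In particular $\Psi$ is complete.
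\end{proof}

\subsection{Proof of Theorem \ref{t:app}}

We begin with (2), and work on the manifold $M\setminus\Lambda$. There $\Phi$ is arbitrarily close to a tame flow without fixed points. This is Proposition \ref{p:tame} for $n\ge6$, and for $n\le3$ the flow is already tame. By Theorem \ref{t:real} and Remark \ref{r:close}(1), the tame flow is arbitrarily close to a flow generated by a continuous field. By Remark \ref{r:close}(3), that flow is arbitrarily close to a smooth flow $\Psi$. Require that
$$
d(\Psi_tx,\Phi_tx)<\min\{\ve(x),\,d(x,\Lambda)\},\qquad x\notin\Lambda,\ |t|\le1 .
$$
Then $\Psi$ extends continuously by $\Phi$ on $\Lambda$, and (2) follows.

For (1), apply (2) with $\Lambda=\Fix\Phi$ and the majorant $\ve/2$. Let $Y$ generate $\Psi$ off $\Lambda$. Choose a majorant $\eta$ with $4\eta(\Psi_ux)<\ve(x)$ for all $x$ and all $|u|\le1$. The set
$$
G=\{x:\ d(\Psi_tx,x)<\eta(x)\ \text{ for }|t|\le2\}
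$$
is an open neighborhood of $\Lambda$. Take a smooth $\chi:M\to I$ that vanishes near $\Lambda$ and equals $1$ outside $G$. The field $\chi Y$ is smooth on $M$. In time $t$, with $|t|\le1$, it moves $x$ to $\Psi_sx$ for some $|s|\le1$. We have $s=t$ unless $x'=\Psi_ux\in G$ for some $|u|\le1$. In that case $\Psi_sx$ and $\Psi_tx$ are both within $\eta(x')$ of $x'$, and hence within $\ve(x)/2$ of each other. So the flow of $\chi Y$ is $\ve$-close to $\Phi$. \hfill$\Box$

\section{Dimensions Four and Five}

The restriction on the dimension cannot be removed from either theorem.

\begin{theorem}\label{t:45}
For $n=4$ and $n=5$ there is a tame flow $\Phi$ on a closed smooth $n$-manifold such that no flow equivalent to $\Phi$, on any smooth manifold, is a uniform limit of smooth flows. In particular $\Phi$ is not equivalent to a flow generated by $(\ref{e:inc})$. For $n=4$ the manifold can be the $K3$ surface. For $n=5$ the flow can be a free circle action.
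\end{theorem}

\begin{proof}
A flow generated by (\ref{e:inc}) on a closed manifold is a uniform limit of smooth flows. Indeed, $F$ has smooth approximate selections, and limits of their solutions solve (\ref{e:inc}); see \cite{AC} and \cite[Lemma 2.1]{Li}. So it is enough to prove the first assertion.

We start with an observation. Let $P$ be a closed topological manifold, give $P\times\R$ any smooth structure, and let $t$ be the second coordinate. Choose a smooth function $\sigma$ within $1/10$ of $t$. Let $\psi$ be a smooth flow sufficiently close to translation near $P\times[-9,9]$. Then
$$
\tilde\sigma=\int_{-1/2}^{1/2}\sigma\circ\psi_s\,ds
$$
is smooth and within $1/5$ of $t$ on $P\times(-9,9)$. Its derivative along $\psi$ is $\sigma\circ\psi_{1/2}-\sigma\circ\psi_{-1/2}>0$. Hence $P'=\tilde\sigma^{-1}(0)$ is a closed smooth hypersurface, and $\{|\tilde\sigma|\le2\}\cong P'\times[-2,2]$. In the chain
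\begin{equation}\label{e:chain}
P'\subset P\times[-1,1]\subset\{|\tilde\sigma|\le2\}\subset P\times[-3,3],
\end{equation}
the composition of any two consecutive inclusions is a homotopy equivalence. So each inclusion is one, and $P'\simeq P$. A flow equivalent to translation on $P\times\R$ has a copy of $P$ as a global section, so it is conjugate to translation. The observation therefore applies to it as well.

Let $N$ be Freedman's closed simply connected topological $4$-manifold with intersection form $E_8\oplus E_8$ \cite{Fr}. By Donaldson's theorem \cite{Do}, no closed simply connected smooth $4$-manifold has this form or its negative.

\medskip
\noindent{\em The case $n=5$.} The Kirby--Siebenmann invariant of $N$ vanishes, since $N$ is spin with signature $16$. Hence $N\times S^1$ has a smooth structure \cite{KS}. Let $\Phi$ rotate the second factor. Suppose that an equivalent flow were a limit of smooth flows. Lift to the infinite cyclic cover $N\times\R$. The observation gives a closed smooth $4$-manifold homotopy equivalent to $N$, a contradiction.

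\medskip
\noindent{\em The case $n=4$.} By \cite{Fr}, the $K3$ surface is homeomorphic to the connected sum of $-N$ and three copies of $S^2\times S^2$. Identify the interior of the neck that separates off $-N$ with $S^3\times\R$. Let $\Phi$ be translation there and the identity elsewhere. This is a tame flow.

If an equivalent flow were a limit of smooth flows, the observation would give a smooth homotopy $3$-sphere $P'$ separating the two ends of the neck. By Perelman's theorem \cite{MT}, $P'$ is diffeomorphic to $S^3$. Apply the argument of (\ref{e:chain}) to the sublevel sets of $t$ and $\tilde\sigma$, together with the part of the manifold on that side of the neck. It shows that the side of $P'$ containing the summand $-N$ is simply connected and has intersection form $-(E_8\oplus E_8)$. Capping it off with a smooth ball contradicts Donaldson's theorem.
\end{proof}

\section{Morse-Lyapunov Functions and Other Applications}

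\subsection{Smooth Morse-Lyapunov functions}

We use attractors and Morse decompositions in the sense of \cite{Li}.

\begin{corollary}\label{c:ML}
Let $\Phi$ be a tame flow on $\R^n$, $n\ne4,5$; for instance, any flow on $\R^3$. There is a homeomorphism $h$ of $\R^n$, arbitrarily close to the identity, with the following property. Let $\Omega$ be the basin of any attractor of $\Phi$, let $\{M_1,\dots,M_l\}$ be a Morse decomposition of that attractor into nonempty sets, and put $\mathcal D=\bigcup M_k$. Then there is a proper nonnegative $V\in C^\infty(h\Omega)$, with no critical points outside $h\mathcal D$, such that
\begin{enumerate}
\item[$(1)$] $V\circ h$ takes a constant value $c_k$ on $M_k$, with $c_1<\dots<c_l$;
\item[$(2)$] $V\circ h$ decreases strictly along the orbits of $\Phi$ in $\Omega\setminus\mathcal D$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $h$ be the equivalence of Theorem \ref{t:real}, and let $Y$ be the continuous field. Attractors, basins and Morse decompositions depend only on the oriented orbits, so $h$ preserves them. The map $F(x)=\{Y(x)\}$ satisfies (H1) and (H2). By \cite[Theorem 4.1]{Li}, there is a proper nonnegative smooth $V$ on $h\Omega$ that satisfies (1) and has $\nabla V\cdot Y<0$ outside $h\mathcal D$.
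\end{proof}

Conversely, such a pair $(h,V)$ forces $\Phi$ to be tame on $\Omega\setminus\mathcal D$, because small pieces of the level sets of $V\circ h$ are sections.

\subsection{Generic continuous flows}

Let $M$ be closed. With the metric $\sup_{x,\,|t|\le1}d(\Phi_tx,\Psi_tx)$, the flows on $M$ form a complete metric space $\mathcal F(M)$. A {\em closed orbit} is a periodic orbit or a fixed point. For the analogue of (2) below for homeomorphisms see Hurley \cite{Hu}. For related results on Lipschitz vector fields see Bessa, Torres and Varandas \cite{BTV}.

\begin{corollary}
Let $M$ be closed, of dimension $n\ne4,5$.
\begin{enumerate}
\item[$(1)$] The smooth, structurally stable Axiom A flows are dense in $\mathcal F(M)$.
\item[$(2)$] For a residual set of $\Phi\in\mathcal F(M)$, the closed orbits are dense in the chain recurrent set $CR(\Phi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
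By the theorem of Zeeman and de Oliveira \cite{Ze,Ol}, every smooth vector field is a $C^0$ limit of Axiom A fields satisfying strong transversality. Together with Theorem \ref{t:app} this gives (1).

Next we check that a hyperbolic closed orbit of a smooth flow $\psi$ persists for all nearby $\Phi\in\mathcal F(M)$. A hyperbolic fixed point has nonzero index for $\psi_1$, so $\Phi_1$ has a fixed point nearby. Now let $x$ lie on a hyperbolic periodic orbit of period $T$. Let $\sigma$ be the time coordinate of a smooth flow box centered at $x$, and fix a small $a>0$. For $\Phi$ near $\psi$, the function $\sigma_\Phi=\int_{-a}^a\sigma\circ\Phi_s\,ds$ increases strictly along $\Phi$ near $x$. For $y$ in a small fixed ball about $x$, let $R_\Phi(y)$ be the point where its orbit meets $\{\sigma_\Phi=0\}$ at a time near $T$. This depends continuously on $(\Phi,y)$. The map $R_\psi$ has a nondegenerate fixed point at $x$. So $R_\Phi$ has a fixed point near $x$, and that point is periodic.

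Let $U,U'$ belong to a countable base of $M$, with $\ol U\subset U'$. Consider the union of the set $\{\Phi:CR(\Phi)\cap\ol U=\emptyset\}$ and the interior of the set of flows having a closed orbit that meets $U'$. This union is open, because $CR$ is upper semicontinuous. It contains the flows used in (1), since their hyperbolic closed orbits are dense in the chain recurrent set. So it is dense. Intersecting over all pairs $U,U'$ gives (2).
\end{proof}

\subsection{Semiflows}

Theorem \ref{t:app} also identifies the limits of smooth flows among systems without backward uniqueness.

\begin{corollary}
Let $S$ be a continuous semiflow on a closed smooth manifold $M$ of dimension $n\ne4,5$. Then $S$ is a limit of smooth flows, uniformly on $[0,1]\times M$, if and only if $S_1$ is a uniform limit of homeomorphisms.
\end{corollary}

\begin{proof}
The condition is clearly necessary. Conversely, let $\widehat M$ be the space of complete trajectories of $S$, with its shift flow $\widehat S$, and let $p:\widehat M\to M$ be evaluation at time $0$. The space $\widehat M$ is the inverse limit of copies of $M$ with bonding map $S_1$. By Brown's theorem \cite{Br,An}, if the bonding maps of an inverse sequence of compact metric spaces are uniform limits of homeomorphisms, so are the projections from the limit. Let $h:\widehat M\to M$ be a homeomorphism close to $p$. Since $p\widehat S_t=S_tp$, the flow $h\widehat S_th^{-1}$ is uniformly close to $S_t$ for $0\le t\le1$. Now apply Theorem \ref{t:app} to this flow.
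\end{proof}

\begin{remark}
We have not decided when the equivalence in Theorem \ref{t:real} can preserve time in the presence of fixed points. We have also not treated multivalued semiflows, for which the analogues of (Q1) and (Q2) can be asked.
\end{remark}

\end{document}
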